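\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{The Sharp Decay Threshold for the Uniform Bound of the Highest Energy
in 3D Incompressible Elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article determines how much spatial decay of the data is needed to keep
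the highest-order energy bounded in 3D incompressible isotropic
elastodynamics. Lei and Wang proved a uniform bound for the generalized energy
$E_k$, $k\ge9$, when $E_k(0)$ is small. We show, for every isotropic material,
that it suffices for the data to be small in an unweighted Sobolev space and
to have $\mu>\frac12$ small derivatives along rotations and dilations. In
particular a weight $\jb x^\mu$ is enough. Then every Sobolev norm and every
$E_k$, $k\geq 9$, which is finite initially stays bounded, however large it is.
The exponent $\frac12$ is optimal. For all materials outside a family of
codimension one, data which are arbitrarily small in $H^N$ with weight
$\jb x^{1/2}$ produce solutions with arbitrarily large $H^N$ norm, although the
null condition holds. The bound combines Alinhac's ghost weight with a
fractional form of the vector field method. The growth is caused by the
birefringence of shear waves.
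\end{abstract}

\section{Introduction}

This article studies the highest Sobolev norms of small solutions of the 3D
incompressible isotropic elastodynamics \eqref{eq}. The unknown is $U=(v,G)$,
where $v$ is the velocity and $F=I+G$ is the deformation gradient (the notation
is collected in Section 2). Sideris and Thomases \cite{ST1,ST2} constructed
global solutions for data small in the weighted space $H^k_\Lambda$, with a
bound for the top generalized energy $E_k(t)$ which grows in time. Alinhac
\cite{A2} suggested that growth of this kind may really occur. Lei and Wang
\cite{LW} showed that $E_k(t)$ stays bounded if $k\ge9$ and $E_k(0)$ is below a
threshold depending on $k$. Their hypothesis asks for the smallness of at least
nine rotation and scaling derivatives.

We show that any number of such derivatives greater than one half is enough,
and that one half is not. For a dilation factor $\lambda$ and a rotation $Q$,
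put $g=(\lambda,Q)$, $|g|=|\log\lambda|+|Q-I|$, and
\begin{equation}\label{action}
U^g(t,x)=(Qv,QGQ^T)(\lambda t,\lambda Q^Tx),\qquad
[U_0]_\mu=\sup_{0<|g|\le1,\ \lambda\le1}\frac{\|U_0^g-U_0\|_{L^2}}{|g|^\mu}.
\end{equation}
For $0<\mu\le1$ one has
\begin{equation}\label{compare}
[U_0]_\mu\lesssim\|U_0\|_{H^1_\Lambda},\qquad
[U_0]_\mu\lesssim\|\jb x^\mu U_0\|_{L^2}+\|\jb x^\mu\nabla U_0\|_{L^2}.
\end{equation}
The strain energy is $W(F)=\bar W(I_1,I_2)$, where $\bar W$ is smooth and
$I_1,I_2$ are the first two principal invariants of $F^TF$. We assume that the
shear modulus is positive and normalize it, and we name one further constant:
\begin{equation}\label{moduli}
2(\partial_1\bar W+\partial_2\bar W)(3,3)=1,\qquad c_*=-\partial_2\bar W(3,3).
\end{equation}
The Hookean material is $\bar W=I_1/2$. Our main results are the following.

\begin{thm}\label{main}
Let $\frac12<\mu\le1$ and let $N>\frac{6\mu}{2\mu-1}$ be an integer. There is
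$\epsilon_0>0$, depending only on $W,\mu,N$, such that if $U_0$ satisfies the
constraints \eqref{con} and
\[
\|U_0\|_{H^N}+[U_0]_\mu\le\epsilon_0,
\]
then \eqref{eq} has a unique global solution $U\in C([0,\infty);H^N)$. It
scatters to a linear solution in $H^{N-1}$. Moreover:
\begin{itemize}
\item[(i)] if $U_0\in H^m$ for an integer $m\ge0$, then
$\sup_{t\ge0}\|U(t)\|_{H^m}\le C_m\|U_0\|_{H^m}$;
\item[(ii)] if $U_0\in H^k_\Lambda$ for an integer $k\ge9$, then
\[
\sup_{t\ge0}E_k^{1/2}(t)\le
C_k\big(1+\|U_0\|_{H^k_\Lambda}\big)^{C_k}\|U_0\|_{H^k_\Lambda}.
\]
\end{itemize}
\end{thm}

No smallness of $\|U_0\|_{H^k_\Lambda}$ is assumed, and $\epsilon_0$ does not
depend on $m$ or $k$. The case $\mu=1$, $N=7$ contains the theorems of
\cite{LW}.

\begin{thm}\label{growth}
Suppose that $c_*\ne0$. For every integer $N\ge4$ and all $\epsilon,M>0$ there
is a smooth solution of \eqref{eq}, \eqref{con} on some interval $[0,T]$ with
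\[
\sum_{d\le N}\|\jb x^{1/2}\nabla^dU(0)\|_{L^2}\le\epsilon,\qquad
\sup_{0\le t\le T}\|U(t)\|_{H^{N-1}}\le\epsilon,\qquad
\|U(T)\|_{H^N}\ge M.
\]
\end{thm}

By \eqref{compare}, Theorem \ref{main} is therefore false for every
$\mu\le\frac12$ when $c_*\ne0$, however large $N$ is. In particular it is false
without weights. This applies to every Mooney--Rivlin material other than the
Hookean one.

\begin{rem}
We do not determine the threshold when $c_*=0$, and we do not claim that the
condition on $N$ is optimal. Theorem \ref{growth} is a norm inflation
statement. It does not produce a single solution with unbounded norm.
\end{rem}

Let us recall some related work. Small data global existence under the null
condition goes back to Christodoulou \cite{C} and Klainerman \cite{K}. For 2D
incompressible elastodynamics, Lei, Sideris and Zhou \cite{LSZ} proved almost
global existence, Lei \cite{L} and then Wang \cite{W} proved global existence,
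and Cai \cite{Cai} bounded the highest energy. For the Hookean material, Zhang
and Zhou \cite{ZZ1} proved global well-posedness in the critical Besov space,
with no weight. Their proof uses the wave map structure of that material in
Lagrangian coordinates, and it does not address $E_k$. Theorem \ref{growth}
shows that unweighted $H^N$ stability fails for general materials.

For local quasilinear wave equations with quadratic null forms in 3D, Pusateri
and Shatah \cite{PS} use the weight $|x|^2$. Gao and Yin \cite{GY} use
$\jb x^{1+}$ for the Chaplygin gas and related systems, with a growing bound on
the top energy. Zhang and Zhou \cite{ZZ2} treat scalar equations using only
$2+$ angular derivatives, at lower Sobolev regularity than ours. For cubic
nonlinearities any positive weight suffices \cite{GLY}.

The proofs rest on three ideas. First, the ghost weight of Alinhac \cite{A1},
with the good unknowns of \cite{LSZ,LW}, gives an $L^2$ bound for the
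difference of two solutions which is uniform in time. Since $U^g$ is a
solution, this propagates a fractional number of vector fields without any
commutation. Second, the ghost weight estimate needs only space-time
integrability of the coefficients, and no pointwise decay rate. We show that
this integrability costs just over one half of a vector field, by combining
identities of Klainerman--Sideris type \cite{KS} with the endpoint Strichartz
estimate of \cite{MNNO}. Third, a strained material is birefringent \cite{TB}.
If $c_*\ne0$, the two shear speeds differ at first order by the
\emph{modulus} of a component of the strain. A wave whose strain axes rotate
therefore shifts the frequency of a shorter wave without any cancellation. We
follow the short wave with a Gaussian beam \cite{R}. The use of short waves on
a deforming background is borrowed from fluid dynamics \cite{FV,LH,BL}.

The paper is organized as follows. Sections 2 and 3 describe the equations,
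their null structure and the commuted equations. Section 4 contains calculus
inequalities, and Section 5 treats the pressure. Section 6 proves the
space-time estimate for the good unknown, and Section 7 the energy estimate.
Theorem \ref{main} is proved in Sections 8 and 9, and Theorem \ref{growth} in
Section 10.

\section{Preliminaries}

We write $\|\cdot\|$ for the norm of $L^2(\R^3)$, $r=|x|$, $\omega=x/r$ and
$\jb s=(1+|s|^2)^{1/2}$. Repeated indices are summed. The $j$-th column of a
matrix $H$ is $H_j$, and
\[
(\nabla w)_j=\partial_jw,\qquad\nabla\cdot H=\partial_jH_j,\qquad
(\curl H)_{lj}=\partial_lH_j-\partial_jH_l.
\]
The letter $V=(w,H)$ denotes a pair of a vector field and a matrix field. We
call $V$ \emph{solenoidal} if $w$ and all $H_j$ are divergence free. The Leray
projector $\PP$ acts on the first entry of a pair.

In Eulerian coordinates the equations of motion are
\begin{equation}\label{eq}
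\partial_tv+v\cdot\nabla v+\nabla p=\nabla\cdot(W'(F)F^T),\qquad
\partial_tF+v\cdot\nabla F=\nabla v\,F,\qquad\nabla\cdot v=0,
\end{equation}
with the constraints
\begin{equation}\label{con}
U\text{ is solenoidal},\qquad\det(I+G)=1,\qquad
(\curl G)_{lj}=G_j\cdot\nabla G_l-G_l\cdot\nabla G_j.
\end{equation}
The second constraint reads
\begin{equation}\label{trace}
\tr G=-\tr\adj G-\det G.
\end{equation}

The generators of the action \eqref{action} are $S=t\partial_t+r\partial_r$ and
the rotation fields $\widetilde\Omega_i$, which differ from
$\Omega_i=(x\wedge\nabla)_i$ by constant matrices. We write $Z$ for any of
these four. As in \cite{LW}, $E_k(t)$ is the sum of the squared $L^2$ norms of
all products of at most $k$ of $\partial_t,\nabla,\widetilde\Omega,S$ applied
to $U$. The norm of $H^k_\Lambda$ is formed in the same way from
$\nabla,\widetilde\Omega,r\partial_r$.

The first bound in \eqref{compare} follows by integrating along a
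one-parameter subgroup. For the second, cut $U_0$ off smoothly at radius
$|g|^{-1}$. Integrate along the subgroup for the inner part, and use the
triangle inequality for the outer part.

\begin{lemma}\label{strain}
There is a smooth function $\Phi$, defined near $0$ and invariant under
$G\mapsto QGQ^T$, such that $W(F)=\mathrm{const}+\frac12|F|^2+\Phi(G)$ when
$\det F=1$, and
\[
\Phi(G)=c_*\det(G+G^T)+O(|G|^4).
\]
In particular, for all vectors $\theta,\theta',\theta''$,
\begin{equation}\label{null}
\Phi'''(0)[\theta\otimes\omega,\theta'\otimes\omega,\theta''\otimes\omega]=0.
\end{equation}
\end{lemma}

\begin{proof}
Put $s_2=|G|^2-2\tr\adj G-2\det G$ and $s_3=\det(G+G^T+G^TG)$. If $\det F=1$,
then $I_1=3+s_2$ by \eqref{trace}, and $I_1-I_2=\det(F^TF-I)=s_3$. Take
$\Phi=\bar W(3+s_2,3+s_2-s_3)-\bar W(3,3)-s_2/2$ and use \eqref{moduli}. The
matrix $\theta\otimes\omega+\omega\otimes\theta$ has rank at most two, so
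\eqref{null} follows by polarization.
\end{proof}

Changing $W$ off $\{\det F=1\}$ changes only the pressure. Put
$A=\mathrm{Id}+\Phi''(G)$, $D_t=\partial_t+v\cdot\nabla$ and
$D_j=F_j\cdot\nabla$. These four vector fields are divergence free and commute
with each other. The system becomes
\begin{equation}\label{sym}
D_tv+\nabla p=(AD_jG)_j,\qquad D_tG_j=D_jv.
\end{equation}
Let $\cA V=(\nabla\cdot H,\nabla w)$, which is a skew-adjoint operator. Then
\eqref{sym} reads
\begin{equation}\label{sys}
(\partial_t-\cA)U+(\nabla p,0)=\cB(U,\nabla U)+\cC(G)\nabla G,
\end{equation}
where $\cC$ is smooth, $\cC(G)=O(|G|^2)$, and
\[
\cB(U,\nabla V)=\big(-v\cdot\nabla w+G_j\cdot\nabla H_j
+\Phi'''(0)[G,\partial_jH]_j,\ -v\cdot\nabla H+\nabla w\,G\big).
\]

\begin{rem}
In \cite[Section 10]{LW} the general isotropic system is treated as a cubic
perturbation of the Hookean one. When $c_*\ne0$ there is also the quadratic
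term containing $\Phi'''(0)$. We keep it throughout. It is the source of
Theorem \ref{growth}.
\end{rem}

The system \eqref{sym} is symmetrized by $\mathrm{diag}(I,A)$, and $\nabla p$
is orthogonal to divergence free fields. We use the classical local theory
(see \cite{M,ST2}) in the following form. Data in $H^m$, $m\ge3$, which satisfy
\eqref{con} and are small in $H^3$, give a unique solution in $C([0,T];H^m)$.
It satisfies \eqref{con}, depends continuously on the data, and continues as
long as its $H^3$ norm stays small. For data in $H^k_\Lambda$, $k\geq9$, $E_k$
is finite and continuous on an interval, which extends as long as $E_k$ stays
bounded.

We next describe the null structure. Outgoing shear waves take values in
\[
\Pi_\omega=\{\iota(\theta):\theta\cdot\omega=0\},\qquad
\iota(\theta)=(-\theta,\theta\otimes\omega).
\]
The \emph{good unknown} $V^\perp$ is the component of $V$ orthogonal to
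$\Pi_\omega$. Thus
\begin{equation}\label{good}
|V^\perp|\sim|w+H\omega|+|H-H\omega\otimes\omega|+|w\cdot\omega|
\sim|w+H\omega|+|H-H\omega\otimes\omega|+|\tr H|.
\end{equation}
A \emph{null form} $\cQ(V,V')$ is a bilinear map, with bounded coefficients
depending on $\omega$, which vanishes on $\Pi_\omega\times\Pi_\omega$.

\begin{lemma}\label{structure}
Let $B(V',\nabla V)$ be one of $w'\cdot\nabla V$, $H'_j\cdot\nabla V$,
$\Phi'''(0)[H',\partial_jH]_j$. There are null forms $\cQ_l$ such that
\[
B(V',\nabla V)=\cQ_l(V',\partial_lV)+O(|V'||\curl H|).
\]
Moreover, $\partial_lV=\omega_lV_*+O(|(\nabla V)^\perp|+|\curl H|)$ for some
$V_*\in\Pi_\omega$ with $|V_*|\lesssim|\nabla V|$.
\end{lemma}

\begin{proof}
Put $\Theta_l=\partial_lV-\iota((\curl H)_{lj}\omega_j)$, a linear function of
$\nabla V$. If $\partial_lV=\iota(\theta_l)\in\Pi_\omega$ for each $l$, then
$(\curl H)_{lj}=\theta_l\omega_j-\theta_j\omega_l$, and so
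$\Theta_l=\omega_l\,\iota(\omega_j\theta_j)$. By linearity this gives the
second claim. If also $V'\in\Pi_\omega$, then $B(V',\Theta)=0$, by
$w'\cdot\omega=H'_j\cdot\omega=0$ and \eqref{null}. Hence $B(V',\Theta)$ is a
sum of null forms in $(V',\partial_lV)$.
\end{proof}

\section{Commutation}

We write $\Gamma^\alpha=\nabla^dZ^j$ for a product of $j$ fields $Z$ followed
by $d$ spatial derivatives. Its order is $|\alpha|=j+d$. A \emph{term of type
$(j,d)$} is either a null form $\cQ(\Gamma^{\beta_1}U,\Gamma^{\beta_2}U)$, or a
function bounded by $C\prod_{i=1}^n|\Gamma^{\beta_i}U|$ with
$3\le n\le j+d+2$. In both cases the factors must carry altogether $j$ fields
$Z$ and $d$ derivatives. We shall use the linear system
\begin{equation}\label{lin}
(\partial_t-\cA)V+(\nabla\tilde p,0)=\cB(U,\nabla V)+\cC(G)\nabla H+R,\qquad
V\text{ solenoidal},
\end{equation}
and the notation $\cL V=((\partial_t-\cA)V,\curl H)$.

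\begin{lemma}\label{comm}
Let $V=\Gamma^\alpha U$ with $\Gamma^\alpha=\nabla^dZ^j$.
\begin{itemize}
\item[(a)] $V$ solves \eqref{lin}, where $R$ is a finite sum of terms of type
$(j,d+1)$ whose factors have order at most $|\alpha|$.
\item[(b)] Up to an application of $\PP$, $\cL V$ is a finite sum of terms of
type $(j,d+1)$.
\item[(c)] $\tr H$ is a sum of products of two or three factors
$\Gamma^\beta U$, carrying altogether $j$ fields $Z$ and $d$ derivatives.
\end{itemize}
\end{lemma}

\begin{proof}
Every $U^g$ satisfies \eqref{sys}, \eqref{con} and \eqref{trace}.
Differentiate these identities $j$ times in $g$ and $d$ times in $x$. Apply
Lemma \ref{structure} to the quadratic terms of \eqref{sys} and of the curl
constraint. The resulting errors $O(|\Gamma^\beta U||\curl\Gamma^\gamma G|)$
are cubic, by the differentiated curl constraint. In each term of $R$ at least
two factors are differentiated, which gives (a). For (b), note that $\PP$ fixes
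$(\partial_t-\cA)V$ and removes the pressure. Part (c) comes from
\eqref{trace}.
\end{proof}

\section{Calculus Inequalities}

Fix $\sigma\in(\frac12,1)$, to be chosen in Section 8. Space-time norms are
taken over $[0,T]\times\R^3$, and until Section 10 no constant depends on $T$.
Put
\[
z(V)=\|\jb{t-r}^{-\sigma}V^\perp\|+\jb t^{-\sigma}\|V\|,\qquad
\|V\|_X=\|V\|_{L^\infty L^2}+\|z(V)\|_{L^2_t},
\]
and $z_m(V)=\sum_{d\le m}z(\nabla^dV)$. A pair of nonnegative functions
$(a(t),b(t))$ \emph{dominates} $V$ if
\[
|V|\le a,\qquad|V|\le a\jb{t-r}^{-\sigma}+b,\qquad|V^\perp|\le b.
\]
Let $\|V\|_Y$ be the infimum of $\|a\|_{L^2}+\|b\|_{L^1}$ over such pairs. Any
null form satisfies $|\cQ(V,V')|\lesssim|V^\perp||V'|+|V||V'^\perp|$.
Therefore, if $(a,b)$ dominates $V$,
\begin{equation}\label{bil}
\|\cQ(V,V')\|\lesssim b\|V'\|+a\,z(V'),\qquad
\|\cQ(V,V')\|_{L^1L^2}\lesssim\|V\|_Y\|V'\|_X.
\end{equation}
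Let $\dot P_\nu$, $\nu\in2^{\mathbb Z}$, be radial Littlewood--Paley
projections. Put $P_1=\sum_{\nu\le1}\dot P_\nu$, and $P_\nu=\dot P_\nu$ for
$\nu\ge2$.

\begin{lemma}\label{LP}
For $\nu\ge1$ and $d,m\ge0$ we have
$z(\nabla^dP_\nu V)\lesssim\nu^{d-m}z_m(V)$. If $(a,b)$ dominates $P_\nu V$,
then $C\nu^d(a,b+\jb t^{-\sigma}a)$ dominates $\nabla^dP_\nu V$.
\end{lemma}

\begin{proof}
Let $x'=x-y=r'\omega'$. Then $\jb{t-r}$ and $\jb{t-r'}$ agree up to a factor
$C\jb y$. Also
\[
|\omega-\omega'|\lesssim\jb y\jb{r'}^{-1},\qquad
\jb{r'}^{-1}\jb{t-r'}^{-\sigma}\lesssim\jb t^{-\sigma}.
\]
Hence translation by $y$ increases $z$ by at most a factor $C\jb y^2$. It
replaces a dominating pair $(a,b)$ by $C\jb y(a,b+\jb t^{-\sigma}a)$. The
usual proofs of Bernstein's inequalities, by convolution with Schwartz kernels
at scale $\nu^{-1}\le1$, now apply.
\end{proof}

Until the end of Section 9, $U$ is a solution on $[0,T]$ with
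\begin{equation}\label{boot}
\sum_{\nu\ge1}\nu\|P_\nu U\|_Y+\|U\|_{L^\infty H^3}\le\delta,
\end{equation}
where $\delta$ is a small fixed constant. Choose nearly optimal pairs
$(a_\nu,b_\nu)$ for $P_\nu U$, and fix
\begin{equation}\label{ab}
a=\sum\nu a_\nu,\qquad b=\sum\nu(b_\nu+\jb t^{-\sigma}a_\nu),\qquad
\text{so that}\quad\|a\|_{L^2}+\|b\|_{L^1}\lesssim\delta.
\end{equation}
Then $C(a,b)$ dominates $U$ and $\nabla U$, and $|\curl G|\lesssim a^2$.

\begin{lemma}\label{tame}
Let $m\ge1$ and $d\le m+1$. A term of type $(0,d)$ whose factors have order at
most $m$ is bounded in $L^2$ by
$C_m\big((a^2+b)\|U\|_{H^m}+a\,z_m(U)\big)$.
\end{lemma}

\begin{proof}
In a product of $n\ge3$ factors, the factors are derivatives of $(U,\nabla U)$
of total order at most $m-1$. The Gagliardo--Nirenberg inequality bounds the
product by $\|U\|_{W^{1,\infty}}^{n-1}\|U\|_{H^m}\lesssim a^2\|U\|_{H^m}$.

For $\cQ(\nabla^{d_1}U,\nabla^{d_2}U)$ with $\min(d_1,d_2)\le1$, use
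\eqref{bil}. Otherwise $d_1,d_2\le m-1$. Decompose both factors dyadically, and
apply \eqref{bil} with the lower frequency factor dominated. By Lemma \ref{LP},
the part in which the first factor has the lower frequency is at most
\[
C\sum_{\nu\le\nu'}\nu^{d_1}\nu'^{\,d_2-m}
\big((b_\nu+\jb t^{-\sigma}a_\nu)\|U\|_{H^m}+a_\nu z_m(U)\big).
\]
The sum over $\nu'$ gives a factor $C\nu^{d-m}\le C\nu$. The other part is
symmetric.
\end{proof}

\section{Bound for the Pressure}

\begin{lemma}\label{pressure}
A solution of \eqref{lin} satisfies
\begin{equation}\label{div}
D_tw+\nabla p_1=D_j(AH)_j+f,\qquad D_tH_j=D_jw+f'_j,
\end{equation}
where
\[
\|p_1\|\lesssim a\|V\|,\qquad
\|f\|+\|f'\|\lesssim\|R\|+(a^2+b)\|V\|+a\,z(V).
\]
\end{lemma}

\begin{proof}
Write $R=(R_1,f')$ and $f_0=R_1-((D_jA)H)_j$. Then \eqref{lin} is \eqref{div}
with $\tilde p,f_0$ in place of $p_1,f$. We have
\[
((D_jA)H)_j=\Phi'''(0)[H,\partial_jG]_j+O(a^2|H|),
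\]
so Lemma \ref{structure} and \eqref{bil} give the stated bound for $f_0$. Put
$f=\PP f_0$. Since $V$ is solenoidal, taking the divergence gives
$\nabla\tilde p=\nabla p_1+(I-\PP)f_0$, where
\[
p_1=\Delta^{-1}\partial_i\partial_l\big(F_{lj}(AH)_{ij}-H_{il}-v_lw_i\big).
\]
The expression in parentheses is $O(|U||V|)$.
\end{proof}

\section{Estimate for the Good Unknown}

This section is linear. For solenoidal $V$ define
\[
\|V\|_{\cD^s}=\|V(0)\|_{H^s}+\|\cL V\|_{L^1H^s},\qquad
\|V\|_{\cD^{s,\kappa}}=\|V\|_{\cD^s}+\sup_g|g|^{-\kappa}\|V^g-V\|_{\cD^s}.
\]
From now on $g$ ranges over the set in \eqref{action}. Since $\lambda\le1$,
$V^g$ is defined on $[0,T]$, and $V\mapsto V^g$ is uniformly bounded on $X$,
$Y$ and $\cD^s$. By Duhamel's formula,
$\|V\|_{L^\infty H^s}\le\|V\|_{\cD^s}$.

The first lemma is a form of the pointwise estimates in \cite{KS,LSZ,LW}.

\begin{lemma}\label{KS}
If $\nabla\cdot w=0$ and $\curl H=0$, then
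\[
|t-r||\cA V|+(t+r)|(\cA V)^\perp|\lesssim|V|+|ZV|+t|(\partial_t-\cA)V|.
\]
\end{lemma}

\begin{proof}
Write $\cA V=(\eta,J)$, and let $\equiv$ mean equality up to terms bounded by
the right side. Since $r\partial_jV\equiv\omega_jr\partial_rV$, we have
$rJ\equiv rJ\omega\otimes\omega$ and
\[
r\partial_rH_j=r\omega_l\partial_jH_l\equiv r\omega_j\omega_l\partial_rH_l
\equiv r\omega_j\eta.
\]
The relation $SV\equiv0$ thus gives $t\eta+rJ\omega\equiv0$ and
$tJ+r\eta\otimes\omega\equiv0$. It follows that
\[
(t+r)(J-J\omega\otimes\omega)\equiv0,\qquad(t\pm r)(\eta\pm J\omega)\equiv0.
\]
Since $\tr J=0$, the lemma follows from \eqref{good}.
\end{proof}

We use the following theorem of Machihara, Nakamura, Nakanishi and Ozawa
\cite{MNNO}. If $\Box\phi=0$ on $\R^{1+3}$ and $1\le p<\infty$, then
\begin{equation}\label{MNNO}
\|\phi\|_{L^2_tL^\infty_rL^p_\omega}\le C_p\|\nabla_{t,x}\phi(0)\|.
\end{equation}

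\begin{lemma}\label{unit}
Let $V$ be solenoidal, with spatial Fourier support in a fixed annulus. Let
$K\ge1$, and suppose that $\|Z^jV\|_{\cD^0}\le K^j$ for $j=0,1,2$. Then
$\|V\|_Y\le C_pK^{\sigma+2/p}$ for $2<p<\infty$.
\end{lemma}

\begin{proof}
Put $\tilde V=\Delta^{-1}\cA V$ and
$n=(\partial_t-\cA)\tilde V=\Delta^{-1}\cA(\partial_t-\cA)V$. Lemma \ref{KS}
applies to $\tilde V$, and
\[
V=\cA\tilde V+(0,H^c),\qquad H^c_j=\Delta^{-1}\partial_l(\curl H)_{lj}.
\]
By Bernstein's inequality, $b_0(t)=\|H^c(t)\|_{L^\infty}$ is $O(1)$ in $L^1_t$
and in $L^\infty_t$, hence also in $L^2_t$.

The fields $Z$ commute with $\cA$ and $\Delta^{-1}$ up to constant multiples of
these operators. On the range of $\cA$ we have $\cA^2=\Delta$, so there
$e^{t\cA}$ produces solutions of the wave equation. By \eqref{MNNO} and
Duhamel's formula, $Z^j\tilde V$ and $Z^j\cA\tilde V$ are $O(K^j)$ in
$L^2_tL^\infty_rL^p_\omega$ for $j\le2$. On the sphere,
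\[
\|f\|_{L^\infty}\lesssim K^{2/p}(\|f\|_{L^p}+K^{-1}\|\Omega f\|_{L^p}).
\]
Hence the function
$a_0(t)=\|\cA\tilde V\|_{L^\infty}+\|\tilde V\|_{L^\infty}
+K^{-1}\|Z\tilde V\|_{L^\infty}$ satisfies $\|a_0\|_{L^2}\lesssim K^{2/p}$.

Next put $b_1(t)=\sum_{j\le2}K^{-j}\|\Omega^jn\|$, so that
$\|b_1\|_{L^1}\lesssim1$. We combine Bernstein's inequality with
\[
\|f\|_{L^\infty(\mathbb S^2)}\lesssim
K\|f\|_{L^2(\mathbb S^2)}+K^{-1}\|f\|_{H^2(\mathbb S^2)},\qquad
r\|f(r\,\cdot)\|_{L^2(\mathbb S^2)}\lesssim\|f\|_{H^1(\R^3)}.
\]
This gives $|n|\lesssim b_1\min(1,K/r)$. If $|t-r|\ge K$, then
$t/|t-r|\le1+r/K$, and so $t|n|\lesssim|t-r|b_1$. Lemma \ref{KS} and the
trivial bound $|\cA\tilde V|\le a_0$ now yield
\[
|\cA\tilde V|\lesssim a_0\min\Big(1,\frac K{|t-r|}\Big)+b_1,\qquad
|(\cA\tilde V)^\perp|\lesssim a_0\min\Big(1,\frac Kt\Big)+b_1.
\]
So $V$ is dominated by $C\big(K^\sigma a_0+b_0,\ a_0\min(1,K/t)+b_0+b_1\big)$.
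Finally, $\|\min(1,K/t)\|_{L^2}\lesssim K^{1/2}$.
\end{proof}

\begin{lemma}\label{decay}
Let $\sigma<\kappa\le1$, $s\ge0$ and $\nu\ge1$. For solenoidal $V$,
\[
\|P_\nu V\|_Y\lesssim\nu^{1-s}\|V\|_{\cD^{s,\kappa}}.
\]
\end{lemma}

\begin{proof}
Suppose first that $V$ has frequency comparable to one. For $K=1,2,4,\dots$
choose smooth probability densities $\varphi_K$, with respect to Haar measure
on $(0,\infty)\times SO(3)$, supported in $\{|g|\le1/K,\ \lambda\le1\}$, whose
derivatives of order $j\le2$ are $O(K^j)$ in $L^1$. Put $\varphi_{1/2}=0$ and
\[
V_K=\int(\varphi_K-\varphi_{K/2})(g)\,V^g\,dg,\qquad\text{so that }V=\sum_KV_K.
\]
A field $Z$ applied to $V_K$ falls on the density. For $K\ge2$ the density and
its derivatives have mean zero, so $V^g$ may be replaced by $V^g-V$. Thus
$\|Z^jV_K\|_{\cD^0}\lesssim K^{j-\kappa}\|V\|_{\cD^{0,\kappa}}$ for all $K$.
Apply Lemma \ref{unit} with $\sigma+2/p<\kappa$ and sum over $K$. This gives
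$\|V\|_Y\lesssim\|V\|_{\cD^{0,\kappa}}$.

If $V$ has frequency comparable to $\nu\in2^{\mathbb Z}$, apply this to
$V(t/\nu,x/\nu)$, whose $\cD^{0,\kappa}$ norm is $\nu^{3/2}$ times that of $V$.
Since $\jb{\nu y}^{-\sigma}\le\max(1,\nu^{-\sigma})\jb y^{-\sigma}$, rescaling
the dominating pair gives
\[
\|V\|_Y\lesssim\nu^{3/2}\big(\nu^{-1/2}\max(1,\nu^{-\sigma})+\nu^{-1}\big)
\|V\|_{\cD^{0,\kappa}}\lesssim(\nu+\nu^{1-\sigma})\|V\|_{\cD^{0,\kappa}}.
\]
For general $V$, the identity
\[
(\dot P_\nu V)^g-\dot P_\nu V
=\dot P_{\lambda\nu}(V^g-V)+(\dot P_{\lambda\nu}-\dot P_\nu)V
\]
shows that
$\|\dot P_\nu V\|_{\cD^{0,\kappa}}\lesssim\jb\nu^{-s}\|V\|_{\cD^{s,\kappa}}$.
The frequencies $\nu\le1$ can be summed because $\sigma<1$.
\end{proof}

\section{Energy Estimate with a Ghost Weight}

Let $q=q(t-r)$, where $q(0)=0$ and $q'(s)=\jb s^{-2\sigma}$. Then $q$ is
bounded. Put
\[
\mathsf e=\tfrac12(|w|^2+A[H,H]),\qquad
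\mathcal E(V)=\int e^{-q}\,\mathsf e\,dx\sim\|V\|^2.
\]

\begin{lemma}\label{energy}
There is $c>0$ such that every solution of \eqref{lin} satisfies
\[
\frac d{dt}\mathcal E(V)+c\,z(V)^2\lesssim
(\jb t^{-2\sigma}+a^2+b)\|V\|^2+\|V\|\|R\|+\|\tr H\|^2.
\]
\end{lemma}

\begin{proof}
The coefficients are Lipschitz, so Friedrichs' lemma justifies the following
computation for $V\in C([0,T];L^2)$. By \eqref{div},
\[
D_t\mathsf e=D_j\big(w\cdot(AH)_j\big)-\nabla\cdot(p_1w)
+\tfrac12(D_tA)[H,H]+w\cdot f+A[H,f'].
\]
Put $\mathsf j=(1-v\cdot\omega)\mathsf e+w\cdot(AH)F^T\omega$. Integration by
parts gives
\[
\frac d{dt}\mathcal E+\int e^{-q}q'\,\mathsf j
=\int e^{-q}\Big(q'p_1\,w\cdot\omega+\tfrac12(D_tA)[H,H]+w\cdot f+A[H,f']\Big).
\]
We expand $\mathsf j$ in $U$:
\[
\mathsf j=\tfrac12|w+H\omega|^2+\tfrac12|H-H\omega\otimes\omega|^2
+\mathsf j_1+O(|U|^2|V|^2),
\]
\[
\mathsf j_1=-\tfrac12v\cdot\omega\,|V|^2+w\cdot HG^T\omega
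+\Phi'''(0)[G,H,\tfrac12H+w\otimes\omega].
\]
By \eqref{null}, $\mathsf j_1=0$ when $U,V\in\Pi_\omega$. Hence
$|\mathsf j_1|\lesssim|U^\perp||V|^2+|U||V||V^\perp|$. Next,
$(D_tA)[H,H]=\Phi'''(0)[\nabla v,H,H]+O(a^2|V|^2)$. The last claim of Lemma
\ref{structure} and \eqref{null} give
\[
|(D_tA)[H,H]|\lesssim(|(\nabla U)^\perp|+a^2)|V|^2+|\nabla U||V||V^\perp|.
\]
Also $|w\cdot\omega|\lesssim|V^\perp|$. Since $C(a,b)$ dominates $U$ and
$\nabla U$, Lemma \ref{pressure} shows that all the error terms together are at
most
\[
C\big((a^2+b)\|V\|^2+a\|V\|z(V)+\|V\|\|R\|\big).
\]
By \eqref{good}, the first two terms of $\mathsf j$ contribute at least
$2c\,z(V)^2-C\|\tr H\|^2-C\jb t^{-2\sigma}\|V\|^2$. Young's inequality finishes
the proof.
\end{proof}

\section{Global Existence and Sobolev Bounds}

The hypothesis on $N$ says that $\mu(N-3)/N>\frac12$. Fix $s>2$ close to $2$,
and then $\sigma$, so that
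\[
\kappa_0:=\mu\,\frac{N-1-s}N>\frac12,\qquad
\frac12<\sigma<\min(\kappa_0,0.52).
\]
Let $\epsilon=\|U_0\|_{H^N}+[U_0]_\mu$, and assume \eqref{boot}.

\subsection{Sobolev norms}

Let $U_0\in H^m$. Apply Lemma \ref{energy} to all $\nabla^dU$ with $d\le m$,
and add. The terms $R$ are estimated by Lemmas \ref{comm}(a) and \ref{tame}. By
\eqref{trace}, $\|\tr G\|_{H^m}\lesssim a\|U\|_{H^m}$. Young's inequality
absorbs $C_ma\|U\|_{H^m}z_m(U)$, at the cost of $C_m'a^2\|U\|_{H^m}^2$.
Gronwall's inequality and \eqref{ab} then bound the $X$ norms. Using Lemmas
\ref{comm}(b) and \ref{tame} for $\cL U$, we obtain
\begin{equation}\label{Hm}
\sum_{d\le m}\|\nabla^dU\|_X+\sum_{d\le m-1}\|\nabla^dU\|_{\cD^0}
\le C_m\|U_0\|_{H^m}.
\end{equation}
No smallness depending on $m$ has been used.

\subsection{Fractional vector fields}

Let $U'=(v',G')=U^g$ and $V=U'-U$. In this subsection we add
$(a(\lambda t),b(\lambda t))$ to $(a,b)$, so that $C(a,b)$ also dominates $U'$
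and $\nabla U'$. Since $U'$ is a solution, $V$ solves \eqref{lin} with
\[
R=\cB(V,\nabla U')+(\cC(G')-\cC(G))\nabla G'.
\]
Lemma \ref{structure} and \eqref{bil} give
$\|R\|\lesssim(a^2+b)\|V\|+a\,z(V)$. By \eqref{trace},
$\|\tr H\|\lesssim a\|V\|$. Lemma \ref{energy} therefore yields
\[
\|V\|_X\lesssim\|V(0)\|\le\epsilon|g|^\mu.
\]
By Lemma \ref{LP} and \eqref{Hm},
\[
\|\nabla V\|_X\lesssim\epsilon\sum_{\nu\ge1}\min(\nu|g|^\mu,\nu^{1-N})
\lesssim\epsilon|g|^{\mu(N-1)/N}.
\]
Now subtract the equations and the curl constraints of $U$ and $U'$. In
particular $|\curl H|\lesssim a(|V|+|\nabla V|)$. By Lemma \ref{structure},
$\cL V$ is, up to $\PP$, a sum of terms of two kinds. The first are null forms
pairing $V$ or $\nabla V$ with one of $U,U',\nabla U,\nabla U'$. The second are
$O(a^2(|V|+|\nabla V|))$. Hence
\[
\|V\|_{\cD^0}\lesssim\|V\|_X+\|\nabla V\|_X\lesssim\epsilon|g|^{\mu(N-1)/N}.
\]
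By \eqref{Hm}, $\|V\|_{\cD^{N-1}}\lesssim\epsilon$. Interpolation gives
$\|U\|_{\cD^{s,\kappa_0}}\lesssim\epsilon$, and Lemma \ref{decay} gives
\[
\sum_{\nu\ge1}\nu\|P_\nu U\|_Y\lesssim\epsilon\sum_{\nu\ge1}\nu^{2-s}
\lesssim\epsilon.
\]

Thus the left side of \eqref{boot} is at most $C\epsilon\le\delta/2$ if
$\epsilon_0$ is small. It is continuous in $T$: when $T$ increases by $T'$, the
sum increases by at most $C(T'^{1/2}+T')\|U\|_{L^\infty H^3}$. So the solution
is global, and \eqref{boot} and \eqref{Hm} hold for all $T$. This proves
Theorem \ref{main}(i). Since $\cL U\in L^1([0,\infty);H^{N-1})$, the function
$e^{-t\cA}U(t)$ converges in $H^{N-1}$, which is the scattering statement.

\section{The Highest Generalized Energy}

We prove Theorem \ref{main}(ii). The number $D=\|U_0\|_{H^k_\Lambda}$ may be
large, so we weight the higher norms by powers of a small parameter
$\rho\in(0,1]$. Give $\Gamma^\alpha=\nabla^dZ^j$ the length
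$\ell(\alpha)=7j+d$. Let $M=M(T)$ be the least number such that
\begin{equation}\label{M}
\begin{aligned}
\|\Gamma^\alpha U\|_X&\le M\rho^{-(\ell(\alpha)-7)_+}&&(|\alpha|\le k),\\
\|\Gamma^\alpha U\|_{\cD^0}&\le M\rho^{-(\ell(\alpha)-6)_+}&&(|\alpha|\le k-1).
\end{aligned}
\end{equation}
Constants in this section may depend on $k$, but not on $\rho$ or $D$.

\begin{lemma}\label{low}
If $|\beta|\le k-3$, then
$\|\Gamma^\beta U\|_Y+\|\Gamma^\beta U\|_{L^\infty L^\infty}
\lesssim(1+M)\rho^{-(\ell(\beta)-5/4)_+}$.
\end{lemma}

\begin{proof}
The $L^\infty$ bound follows from $H^2\subset L^\infty$. For $\ell(\beta)\le1$
the $Y$ bound follows from \eqref{boot}. Let $\Gamma^\beta=\nabla^dZ^j$ with
$\ell(\beta)\ge2$. Put $V=Z^jU$, $\kappa=0.52$ and $s=d+1.1$. We can write
$s=(1-\kappa)s_0+\kappa s_1$ with
\[
(6-7j)_+\le s_0\le k-1-j,\qquad0\le s_1\le k-2-j,
\]
because $0.48\,(6-7j)_+\le s\le k-j-1.52$. Interpolating \eqref{M} between
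consecutive integers, we find
\[
\|V\|_{\cD^{s_0}}\lesssim M\rho^{-(7j+s_0-6)},\quad
\|ZV\|_{\cD^{s_1}}\lesssim M\rho^{-(7j+s_1+1)},\quad
\|V\|_{\cD^s}\lesssim M\rho^{-(7j+s-6)_+}.
\]
Since $\|V^g-V\|_{\cD^{s_1}}\lesssim|g|\|ZV\|_{\cD^{s_1}}$, it follows that
\[
\|V\|_{\cD^{s,\kappa}}\lesssim M\rho^{-(7j+s-6+7\kappa)}
=M\rho^{-(\ell(\beta)-1.26)}.
\]
As $s>d+1$, Lemmas \ref{LP} and \ref{decay} give
$\|\nabla^dV\|_Y\lesssim\|V\|_{\cD^{s,\kappa}}$.
\end{proof}

Consider a term of type $(j,d)$ with $j\ge1$ and $j+d\le k+1$, whose factors
have order at most $k$. We select a principal factor $\Gamma^\gamma U$. If some
factor has order at least $k-2$, take that one. Otherwise take any factor
containing a field $Z$. Since $k\ge9$, in both cases $\ell(\gamma)\ge7$, and
all other factors have order at most $k-3$. Let $n=7j+d-\ell(\gamma)$ be their
total length. There are two cases.

If $n\ge2$, then $\sum(\ell(\beta_i)-\frac54)_+\le n-\frac54$, the sum being
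over the other factors. Put the principal factor in $X$, and apply \eqref{bil}
or H\"older's inequality together with Lemma \ref{low}. The $L^1L^2$ norm of
the term is at most
\begin{equation}\label{far}
C\eta\,\rho^{-(7j+d-8)},\qquad\eta:=\rho^{1/4}M(1+M)^{k+2}.
\end{equation}
If $n\le1$, each of the other factors is $U$ or $\nabla U$. At each time the
$L^2$ norm of the term is then at most
\begin{equation}\label{near}
C\big((a^2+b)\|\Gamma^\gamma U\|+a\,z(\Gamma^\gamma U)\big).
\end{equation}
In the same way, a product in Lemma \ref{comm}(c) is bounded either by
\eqref{far} in $L^2L^2$, or by $Ca\|\Gamma^\gamma U\|$ in $L^2$ with
$\ell(\gamma)\le\ell(\alpha)$.

Apply Lemma \ref{energy} to $\rho^{\ell(\alpha)-7}\Gamma^\alpha U$ for all
$\Gamma^\alpha$ of order at most $k$ containing a field $Z$, and add. The terms
of $R$ have total length $\ell(\alpha)+1$, and $n=0$ does not occur. Those with
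$n\ge2$ contribute $O(\eta)$ in $L^1L^2$. For those with $n=1$ we have
$\ell(\gamma)=\ell(\alpha)$, and $\Gamma^\gamma$ belongs to the same family.
Young's and Gronwall's inequalities give
\[
\rho^{\ell(\alpha)-7}\|\Gamma^\alpha U\|_X\lesssim D+\eta.
\]
For $|\alpha|\le k-1$, insert this in \eqref{near} and use Lemma
\ref{comm}(b) and \eqref{far}. Since now $\ell(\gamma)\le\ell(\alpha)+1$, we
get $\rho^{\ell(\alpha)-6}\|\Gamma^\alpha U\|_{\cD^0}\lesssim D+\eta$. The
operators without $Z$ are covered by \eqref{Hm}. Altogether,
\[
M\le C_1\big(D+\rho^{1/4}M(1+M)^{k+2}\big),\qquad M(0)\le C_1D,
\]
with $C_1=C_1(k)\ge1$. Choose $\rho$ so that
$C_1\rho^{1/4}(1+3C_1D)^{k+2}=\frac12$. By continuity, $M(T)\le2C_1D$.

This gives the bound in (ii) for all products of $\nabla$ and $Z$. Time
derivatives are removed one at a time, using
$\partial_tU=\cA U+\PP(\cB(U,\nabla U)+\cC(G)\nabla G)$. Indeed $\PP$ commutes
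with all the fields, and in each resulting product all factors but one have
order at most $k-2$, so that they are bounded by Sobolev embedding. The proof
of Theorem \ref{main} is complete.\qed

\section{Growth of the Highest Energy}

We prove Theorem \ref{growth}. Let $c_*\ne0$ and $N\ge4$, and put
$\|f\|_{\cH^m}=\sum_{d\le m}\|\jb x^{1/2}\nabla^df\|$. We may take $\epsilon$
small, and it suffices to obtain $C_N\epsilon$ in place of $\epsilon$. We first
build a small background solution with a ray along which the frequency grows by
a large factor. We then send a short wave along that ray.

The following lemma produces data satisfying the constraints.

\begin{lemma}\label{data}
Let $F=I+G$, with $G\in H^\infty$, satisfy the constraints on $G$ in
\eqref{con}. Let $\zeta\in H^\infty$ be real and divergence free, with
$\|\zeta\|_{H^{N+1}}\le1$. Put $\cT F=\nabla\zeta\,F-\zeta\cdot\nabla F$. Then
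$e^{\cT}F$ satisfies the same constraints. In each of $L^2$, $H^N$ and $\cH^N$,
the norm of $e^{\cT}F-F-\cT F$ is at most $C_N$ times that of $\cT^2F$.
\end{lemma}

\begin{proof}
The constraints say that the columns of $F$ are commuting divergence free
fields with determinant one. The operator $e^{s\cT}$ pushes them forward by the
volume preserving flow of $\zeta$, and so preserves these properties. By the
energy estimate for a transport equation, $e^{s\cT}$ is bounded on the three
spaces for $0\le s\le1$. Now use
$e^{\cT}F-F-\cT F=\int_0^1(1-s)e^{s\cT}\cT^2F\,ds$.
\end{proof}

\subsection{The background}

In one variable we write $f(s)=\int e^{is\tau}\hat f(\tau)\,d\tau$. Fix a real
odd function $\varrho$ with $\hat\varrho\in C_c^\infty(-1,1)$ and
$\varrho'(0)=1$. Fix $y_0\in(0,1]$ such that $\varrho>0$ on $(0,y_0]$.

For $B$ large, cut $\epsilon(\log B)^{-1/2}\jb s^{-1}$ off smoothly between
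$|s|=B$ and $|s|=2B$, and approximate the result in the Schwartz topology. This
gives a real $\chi$ with $\hat\chi\in C_c^\infty$ and
\begin{equation}\label{chi}
\chi>0\text{ on }[0,B],\qquad\||s|^{1/2}\chi\|_{L^2}\le C\epsilon,\qquad
\int_0^B\chi\,ds\ge C^{-1}\epsilon(\log B)^{1/2},
\end{equation}
where $C$ is absolute. In this subsection and the next, $B$ and $\chi$ are
fixed and $L\to\infty$. The symbols $O$ and $o$ may depend on $B$ and $\chi$.

Use the coordinates $\tau=|\xi|-\xi_3$, $\xi_3$ and
$\phi=\arg(\xi_1+i\xi_2)$ on the region $\frac12\le\tau\le\frac32$,
$1\le\xi_3\le3$. Define
\[
\psi=\mathrm{Re}\iiint e^{i(x\cdot\xi-t|\xi|)}\,\hat\chi(L(1-\tau))\,
\hat\varrho(\xi_3-2)\,\frac{d\tau\,d\xi_3\,d\phi}{(\xi_1+i\xi_2)^2},
\]
\[
u=(\partial_2\psi,-\partial_1\psi,0),\qquad U^1=(\partial_tu,\nabla u).
\]
Then $U^1$ is solenoidal, $\partial_tU^1=\cA U^1$, and $U^1$ is invariant under
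the half turn about the $x_3$ axis. The phase equals $(x-te_3)\cdot\xi-t\tau$.
The level sets of $\tau$ are paraboloids, with nonzero Gaussian curvature.
Stationary phase on them gives, for each $d$,
\begin{equation}\label{point}
|\nabla_{t,x}^d\psi|=O\big(L^{-1}\jb{x-te_3}^{-1}\big).
\end{equation}
On the axis, $(\partial_1+i\partial_2)^2\psi$ can be computed exactly. The
conjugate half of $\psi$ produces the factor $e^{4i\phi}$, whose integral is
zero. Hence
\begin{equation}\label{axis}
(\partial_1+i\partial_2)^2\psi\,(t,(t+y)e_3)
=-\pi L^{-1}e^{2iy-it}\chi(t/L)\varrho(y).
\end{equation}

\begin{lemma}\label{back}
For large $L$ there is a smooth solution $\bar U$ of \eqref{eq}, \eqref{con} on
$[0,BL]$, invariant under the half turn, such that
$\|\bar U(0)\|_{\cH^N}\le C_N\epsilon$ and, uniformly on $[0,BL]$,
\[
\|\bar U\|_{H^N}=O(L^{-1/2}),\qquad\|\bar U-U^1\|_{H^N}=o(L^{-1}).
\]
\end{lemma}

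\begin{proof}
Let $m$ be smooth and supported in the coordinate region. The map
$f\mapsto f(\tau(\xi))m(\xi)$ is bounded from $H^s(\R)$ to $H^s(\R^3)$ for
$s=0,1$, hence for $s=\frac12$. The function $f=\hat\chi(L(1-\cdot))$ has $L^2$
norm $O(L^{-1/2})$. Its $\dot H^{1/2}$ norm is independent of $L$, and is at
most $C\epsilon$. Therefore, for every $d$,
\[
\|(u,\partial_tu)(t)\|_{H^d}=O(L^{-1/2}),\qquad
\|(u,\partial_tu)(0)\|_{\cH^d}\le C_d\epsilon+o(1).
\]
Take $\bar v(0)=\partial_tu(0)$ and $\bar F(0)=e^{\cT}I$, with $\zeta=u(0)$. By
Lemma \ref{data} and \eqref{point}, $\bar U(0)-U^1(0)$ is $O(L^{-2})$ in $H^N$
and $O(L^{-1})$ in $\cH^N$.

Let $U^2$ solve $(\partial_t-\cA)U^2=\PP\cB(U^1,\nabla U^1)$ with zero data. It
is solenoidal, because the columns of the second entry of the source are Lie
brackets of divergence free fields. By \eqref{point}, the source has the form
$L^{-2}n(t,x-te_3)$, where $n(t)$ lies in a compact subset of $H^{N+1}$
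independent of $t$ and $L$. Thus
\[
\|U^2(t)\|_{H^{N+1}}^2=L^{-4}\int_0^t\!\!\int_0^t
\big\langle e^{(s'-s)(\cA+\partial_3)}n(s),n(s')\big\rangle_{H^{N+1}}\,ds\,ds'.
\]
The unitary group here has the phases $\xi_3$ and $\xi_3\pm|\xi|$, whose
gradients do not vanish off the $\xi_3$ axis. By the Riemann--Lebesgue lemma it
tends weakly to zero, uniformly on compact sets. So the integrand is bounded,
and tends to zero uniformly as $|s-s'|\to\infty$. Hence
$\|U^2\|_{H^{N+1}}=o(L^{-1})$ on $[0,BL]$.

It follows from \eqref{point} that $U^1+U^2$ solves \eqref{sys} up to an error
$o(L^{-2})$ in $H^N$. Also
$\|U^1\|_{W^{N+1,\infty}}+\|U^2\|_{H^{N+1}}=O(L^{-1})$. Let
$V=\bar U-U^1-U^2$. As long as $\|V\|_{H^N}\le L^{-1}$ and $t\le BL$, the
ordinary $H^N$ energy estimate gives
\[
\|V(t)\|_{H^N}\le o(L^{-1})+O(L^{-1})\int_0^t\|V(s)\|_{H^N}\,ds.
\]
Gronwall's inequality and a continuity argument finish the proof.
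\end{proof}

\subsection{A ray with a large frequency shift}

From now on $A,D_t,D_j$ refer to $\bar U$. For $\xi\ne0$, let
$0<c_-\le c_+$ be the square roots of the eigenvalues of the quadratic form
\begin{equation}\label{acoustic}
\theta\cdot\mathsf A(t,x,\xi)\theta
:=A[\theta\otimes\bar F^T\xi,\theta\otimes\bar F^T\xi]
\end{equation}
restricted to $\theta\perp\xi$. Then $c_\pm\sim|\xi|$. The Hamiltonian
$\mathsf h=\bar v\cdot\xi+c_-$ is smooth where $c_-<c_+$.

\begin{lemma}\label{ray}
Given $K$, one can choose $B$, and then $L$, with the following property. The
Hamiltonian trajectory $(x(t),\xi(t))$ of $\mathsf h$ starting from
$(y_0e_3,e_3)$ stays in $\{c_-<c_+\}$ for $0\le t\le T:=BL$, and
$|\xi(T)|\ge K$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the upper left $2\times2$ block of $\bar G+\bar G^T$. Expand
the determinant in Lemma \ref{strain} along its last row and column. For
$\xi=e_3$, the restricted form \eqref{acoustic} has the matrix
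\[
(1+2\bar G_{33})I-2c_*\adj\Sigma+O(|\bar G|^2).
\]
For $U^1$, the entries $v_3$ and $G_{33}$ vanish identically, and $\Sigma$ is
trace free with eigenvalues $\pm|(\partial_1+i\partial_2)^2\psi|$. By Lemma
\ref{back}, $\bar U-U^1=o(L^{-1})$ in $C^1_x$.

Let $x=(t+y)e_3$, where $0\le t\le BL$ and $y$ lies in a compact subset of
$\{\varrho>0\}$. By \eqref{axis}, the two eigenvalues are then separated by a
fixed multiple of $L^{-1}$, and
\begin{equation}\label{speed}
\mathsf h(t,(t+y)e_3,e_3)=1-\pi|c_*|L^{-1}\chi(t/L)\varrho(y)+o(L^{-1}).
\end{equation}
This holds uniformly, and also after one differentiation in $y$. The
oscillating factor in \eqref{axis} has disappeared.

By the half turn symmetry, the trajectory has the form $x=(t+y)e_3$,
$\xi=\xi_3e_3$. In the variable $s=t/L$, Hamilton's equations and \eqref{speed}
give
\[
\frac{dy}{ds}=-\pi|c_*|\chi(s)\varrho(y)+o(1),\qquad
\frac{d\log\xi_3}{ds}=\pi|c_*|\chi(s)\varrho'(y)+o(1).
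\]
For the limit system, $y$ stays in a compact subset of $(0,y_0]$ on $[0,B]$,
and
\[
\xi_3(B)=\frac{\varrho(y_0)}{\varrho(y(B))},\qquad
\int_{y(B)}^{y_0}\frac{dy}{\varrho(y)}=\pi|c_*|\int_0^B\chi\,ds.
\]
By \eqref{chi}, $y(B)\to0$ as $B\to\infty$. Fix $B$ so that $\xi_3(B)\ge2K$. As
$L\to\infty$ the trajectory converges to the limit one, uniformly on $[0,B]$.
\end{proof}

\subsection{The short wave}

Now $\bar U$ and $T$ are fixed, and a new parameter $h$ tends to zero. The
symbols $O$ and $o$ may depend on $\bar U$ and $T$. To a divergence free
displacement $\zeta(t,x)$ we associate the solenoidal pair
\[
V[\zeta]=\big(D_t\zeta-\zeta\cdot\nabla\bar v,\
\nabla\zeta\,\bar F-\zeta\cdot\nabla\bar F\big).
\]
The variations of $D_t$ and $D_j$ in the direction $V[\zeta]$ are the
commutators $[D_t,\zeta\cdot\nabla]$ and $[D_j,\zeta\cdot\nabla]$. Hence the
operation ``variation plus $\zeta\cdot\nabla$'' commutes with $D_t$ and $D_j$.
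It sends $\bar v$ to $D_t\zeta$ and $\bar F_j$ to $D_j\zeta$. Apply it to
\eqref{sym}. The linearization of the second equation becomes
$D_tD_j\zeta=D_jD_t\zeta$, which always holds. That of the first becomes
\begin{equation}\label{disp}
D_t^2\zeta-D_j\big(A(\nabla\zeta\,\bar F)\big)_j+(\nabla^2\bar p)\zeta
+\nabla\tilde p=0,\qquad\nabla\cdot\zeta=0.
\end{equation}

We use the Gaussian beam construction \cite[Section 2]{R} in the following
form. Let $\mathsf L=\sum_nh^n\mathsf L_n(t,x,-ih\nabla_{t,x})$ be a
differential operator with smooth matrix coefficients. Suppose that
$\mathsf L_0=\mathsf qI$, with $\mathsf q(t,x,\xi_0,\xi)$ real and homogeneous
in $(\xi_0,\xi)$. Take a null bicharacteristic of $\mathsf q$ over
$0\le t\le T$ on which $\partial_{\xi_0}\mathsf q\ne0$. Then there are a phase
$\varphi$ and finitely many smooth amplitudes $\mathsf b_n$, supported near the
curve $x=x(t)$, with these properties:
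\begin{itemize}
\item on the curve, $\varphi$ is real and $\nabla_{t,x}\varphi=(\xi_0,\xi)$;
\item $\mathrm{Im}\,\varphi\ge c|x-x(t)|^2$ on the support, with $c>0$;
\item $\mathsf b_0(0,x(0))$ is any prescribed vector;
\item $\mathsf L(e^{i\varphi/h}\sum h^n\mathsf b_n)$ is bounded by any
prescribed power of $h$ in any prescribed $C^m$ norm.
\end{itemize}
The construction for matrices is the same as for scalars. The eikonal equation
involves only $\mathsf q$, and the transport equations are linear systems of
ordinary differential equations for the Taylor coefficients of $\mathsf b_n$ on
the curve.

Multiply the two equations in \eqref{disp} by $h^2$ and $-ih$, and take
$(\zeta,ih\tilde p)$ as the unknown. The principal symbol is
\[
\mathsf P=\begin{pmatrix}\mathsf A-(\xi_0+\bar v\cdot\xi)^2I&\xi\\
\xi^T&0\end{pmatrix},\qquad
\det\mathsf P=-|\xi|^2\prod_\pm\big((\xi_0+\bar v\cdot\xi)^2-c_\pm^2\big).
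\]
Compose on the right with the differential operator whose symbol is
$\adj\mathsf P$. The result is an operator $\mathsf L$ as above, with
$\mathsf q=\det\mathsf P$. Near the trajectory of Lemma \ref{ray}, lifted by
$\xi_0=-\mathsf h$, the symbol $\mathsf q$ is a nonvanishing multiple of
$\xi_0+\mathsf h$. On it, the range of $\adj\mathsf P$ is the kernel of
$\mathsf P$, which is a line with nonzero $\zeta$ component. We obtain
\[
\zeta=\PP\Big(h^{N+1/4}e^{i\varphi/h}\sum_nh^n\zeta_n\Big),\qquad
\zeta_0(0,x(0))\ne0,
\]
which solves \eqref{disp} with an error $O(h^{2N})$ in $L^\infty L^2$ in the
first equation. Here the field in parentheses has compact support, and its
divergence is as small a power of $h$ as we please. So we may assume that $\PP$
changes it by $O(h^{2N})$ in $C^2([0,T];H^{N+4})$.

We normalize so that $\|\zeta(0)\|=(\epsilon+o(1))h^{N+1}$. The weight $\jb x$
belongs to the Muckenhoupt class $A_2$, so $\PP$ is bounded on $\cH^d$. The
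beam has width $h^{1/2}$. Hence, for $d\le N+2$,
\begin{equation}\label{size}
\|\zeta\|_{\cH^d}=O(h^{N+1-d}),\qquad
\|\zeta\|_{W^{d,\infty}}=O(h^{N+1/4-d}),
\end{equation}
and the same bounds hold for $h\partial_t\zeta$. With $c_-$ evaluated on the
trajectory, we also have
\begin{equation}\label{conc}
\|(-ih\nabla-\xi(t))\zeta\|+\|(hD_t+ic_-)\zeta\|=o(h^{N+1}).
\end{equation}

The amplitude at time $T$ follows from a conservation law. The operators $D_t$
and $D_j$ are divergence free, and $A$ and $\nabla^2\bar p$ are real and
symmetric. So \eqref{disp} gives
\[
\frac d{dt}\,\mathrm{Im}\int\zeta^*\cdot D_t\zeta\,dx=O(h^{3N+1}),
\]
where $\zeta^*$ is the complex conjugate. By \eqref{conc},
$c_-\|\zeta(t)\|^2$ is constant up to $o(h^{2N+2})$. Since $c_-\sim|\xi|$ and
$|\xi(0)|=1$, for small $h$ we get
\begin{equation}\label{amp}
\|D_t\zeta(T)\|\ge c\,\epsilon\,|\xi(T)|^{1/2}h^N,
\end{equation}
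with $c>0$ absolute.

\begin{proof}[Proof of Theorem \ref{growth}]
Let $V=(w,H)=V[\mathrm{Re}\,\zeta]$. Let $U^h$ be the solution with data
$v^h(0)=\bar v(0)+w(0)$ and $F^h(0)=e^{\cT}\bar F(0)$, where $\cT$ is formed
from $\mathrm{Re}\,\zeta(0)$. At $t=0$ the beam concentrates at $y_0e_3$, with
frequency $e_3/h$. Hence
\[
\|\zeta(0)\|_{H^{N+1}}+\|V(0)\|_{\cH^N}\le C_N\epsilon+o(1).
\]
By \eqref{size}, $\|\cT^2\bar F(0)\|_{\cH^d}=O(h^{2N-3/4-d})$ for $d\le N$.
Lemma \ref{data} shows that the data satisfy \eqref{con}, and that for small
$h$
\[
\|U^h(0)\|_{\cH^N}\le C_N\epsilon,\qquad\|(U^h-\bar U-V)(0)\|=o(h^N).
\]
Moreover $U^h(0)\to\bar U(0)$ in $H^{N-1}$, and $N-1\ge3$. So $U^h$ exists and
is smooth on $[0,T]$, and it tends to $\bar U$ in $C([0,T];H^{N-1})$. By Lemma
\ref{back}, its $H^{N-1}$ norm is at most $\epsilon$ if $L$ was chosen large
and $h$ is small.

The pair $\bar U+V$ solves \eqref{sys} up to an error whose $L^2$ norm is
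\[
O\big(h^{2N}+\|V\|_{L^\infty}\|V\|_{H^1}\big)=O(h^{2N-7/4})=o(h^N).
\]
Both $U^h$ and $\bar U+V$ are bounded in $W^{1,\infty}$. The ordinary $L^2$
estimate for their difference gives $\|(U^h-\bar U-V)(T)\|=o(h^N)$.

Let $P$ be the Fourier projection to frequencies larger than $|\xi(T)|/(2h)$.
Then $\|P\bar v(T)\|=o(h^N)$. By \eqref{conc}, $D_t\zeta(T)$ and its conjugate
have frequencies concentrated near $\xi(T)/h$ and $-\xi(T)/h$ respectively. So
\eqref{amp} gives $\|Pv^h(T)\|\ge\frac c2\,\epsilon|\xi(T)|^{1/2}h^N$ for small
$h$. Therefore
\[
\|v^h(T)\|_{H^N}\ge c_N\,\epsilon\,|\xi(T)|^{N+1/2}
\ge c_N\,\epsilon\,K^{N+1/2}.
\]
Since $K$ in Lemma \ref{ray} is arbitrary, the theorem follows.
\end{proof}

\end{document}
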